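\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title{Weak mixing of the Pascal adic transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Vershik's conjecture that the Pascal adic transformation is weakly mixing for each of its Bernoulli measures. This holds for every ordering of the edges of the Pascal graph, and with the best possible rate: for cylinder sets, the mean absolute value of the first $M$ correlations is $O(1/\log M)$. We also show that if the binomial coefficients along a random path are multiplied by a fixed real number that is not an integer, then almost surely infinitely many of the products are at distance at least $1/3$ from the integers.
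\end{abstract}

\maketitle

\section{Introduction}

The Pascal adic transformation sends an infinite path in the graph of Pascal's triangle to its lexicographic successor. It appeared as a map of the interval in the work of Hajian, Ito and Kakutani \cite{HIK}, and Vershik \cite{V82} proposed it as the simplest nontrivial adic transformation. Its nonatomic ergodic measures are the Bernoulli measures $\mu_p$, $0<p<1$, and Vershik conjectured in the 1980s that they are weakly mixing. Petersen and Schmidt \cite{PS} observed that an eigenvalue $\lambda$ must satisfy $\lambda^{d_n(x)}\to1$ for almost every path $x$, where $d_n(x)$ is the binomial coefficient at the $n$th vertex of $x$. The pattern of Pascal's triangle modulo primes excludes the nontrivial roots of unity, and Adams and Petersen \cite{AP} excluded a residual set of numbers very well approximated by them. M\'ela and Petersen \cite{MP} proved that the subshift coding the system is topologically weakly mixing, and Frick, Petersen and Shields \cite{FPS} extended this to all orderings of the edges. Kane \cite{Kane} obtained measure-theoretic weak mixing after inserting spacers. An approach to the conjecture itself is outlined in \cite{V11}, but its author later explained that a proof was still missing \cite{V15,V16}.

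Here we prove the conjecture, for every $p$ and every ordering of the edges. For cylinder sets $A,A'$ we show that
\[
\frac1M\sum_{m=0}^{M-1}\bigl|\mu_p(T^{-m}A\cap A')-\mu_p(A)\mu_p(A')\bigr|\le\frac{C}{\log M},
\]
and that this rate cannot be improved for any $p$ or any ordering (Theorem \ref{thm:wm}). The topological weak mixing theorems of \cite{MP,FPS} are consequences. On the arithmetic side, we show that for each $\theta\notin\Z$ and almost every $x$, the distance from $\theta d_n(x)$ to the integers is at least $1/3$ infinitely often (Theorem \ref{thm:third}). The constant $1/3$ is optimal. In particular $\lambda^{d_n(x)}\to1$ almost everywhere only if $\lambda=1$, which is the statement asked for in \cite[Section 6]{AP}.

The main step says that if $\theta$ times the binomial coefficients is nearly integral throughout a moderately large square, then $\theta$ is extremely close to a rational number whose corresponding multiples are integers (Proposition \ref{prop:local}). As in Pisot's theorem (see \cite{Salem}), we show that the nearest integers satisfy a recurrence. The relevant recurrence has unbounded coefficients, so the errors must first be made very small. For this we use a quantitative form of the Liouville theorem of Dynnikov and Novikov \cite{DN}, proved with a multiplier like those in \cite{LSV}. The rational number is then valid on a triangle, and we find many nonintegral multiples where the path leaves it. That argument develops the ``blocking lines'' and the use of unimodality in \cite{AP}. The last step, from twisted ergodic sums to spectral estimates, follows a standard scheme (see \cite{BS}).

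\section{The Pascal adic and its reorderings}

We describe the transformation through weights on the edges, and then view its measures as random walks.

\subsection{Paths and orderings}

The vertices of the Pascal graph are the points $z=(i,j)\in\N^2$, where $\N=\{0,1,\dots\}$. (In \cite{MP} this vertex is called $(i+j,j)$.) The \emph{level} of $z$ is $|z|=i+j$, and $y\le z$ refers to the coordinatewise order. An edge labeled $0$ runs from $z$ to $z+e_1$, and an edge labeled $1$ from $z$ to $z+e_2$. Thus $X=\{0,1\}^{\{1,2,\dots\}}$ is the space of infinite paths from the origin. Let $S_n(x)$ be the vertex of $x$ at level $n$. The number of paths from the origin to $(i,j)$ is
\[
b(i,j)=\binom{i+j}{i},
\]
and $d_n(x)=b(S_n(x))$.

An \emph{ordering} specifies, at each vertex with two incoming edges, which is first and which is second. In the standard ordering the edge labeled $0$ is always first. Two paths from the origin to the same vertex are compared at the last edge where they differ. Give the second edge into $v$ the \emph{weight} $b(v')$, where $v'$ is the source of the first edge into $v$, and give all other edges weight $0$. Write $w(\gamma)$ for the total weight of a finite path $\gamma$. By induction, $\rho_n(x)=w(x_1\dots x_n)$ is the number of paths to $S_n(x)$ that precede $x_1\dots x_n$.

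\begin{definition}
If $\rho_n(x)<d_n(x)-1$ for some $n$, then $Tx$ is obtained from $x$ by replacing $x_1\dots x_n$ with the next path to $S_n(x)$. The result does not depend on $n$.
\end{definition}

\subsection{Towers and random walks}

Fix $p\in(0,1)$, put $q=1-p$, and let $\mu_p$ be the product measure giving the symbol $0$ probability $p$. The cylinders ending at $z=(i,j)$ all have measure $p^iq^j$, and they form a tower for $T$ of height $b(z)\le2^{|z|}$. The tops of the towers of level $n$ have total measure at most
\begin{equation}\label{eq:tops}
(n+1)\max(p,q)^n,
\end{equation}
and so do their bases. Hence $T$ is an automorphism of $(X,\mu_p)$.

Under $\mu_p$, the sequence $S_n$ is a random walk with steps $e_1,e_2$. We write $\PP_z,\EE_z$ for this walk started at $z$, and we put $z[n]=z+(\lfloor pn\rfloor,\lfloor qn\rfloor)$. By Stirling's formula,
\begin{equation}\label{eq:llt}
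\PP_z(S_n=y)\le Cn^{-1/2}.
\end{equation}
For large $n$ this probability is also at least $cn^{-1/2}$, provided $|y|=|z|+n$ and $y=z[n]+O(\sqrt n)$.

We write $\|\theta\|$ for the distance from $\theta$ to $\Z$, and $e(\theta)=e^{2\pi i\theta}$. The positive constants $c,C$, the symbols $O$ and $o$, and the meaning of ``large'' may depend on $p$. They never depend on $\theta$, on the ordering, or on the vertices involved.

\section{Arrays satisfying Pascal's recurrence}

Call a real function $u$ on a subset of $\Z^2$ a \emph{Pascal array} if
\[
u(z)=u(z-e_1)+u(z-e_2)
\]
whenever all three points are in its domain. Define $Z_ku(z)=u(z-e_k)$, extend $b$ by zero outside $\N^2$, and put
\[
D=1-Z_1Z_2,\qquad a=D^3b.
\]
Then $a$ is a symmetric, integer-valued Pascal array on $\{|z|\ge6\}$, and $a(i,0)=a(0,i)=1$ for $i\ge0$. Working with $a$ in place of $b$ will allow us to treat all orderings together. We use the squares and triangles
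\[
B(z,R)=z+[-R,R]^2,\qquad \nabla(z,h)=\{y\le z:|y|\ge|z|-h\}.
\]

\subsection{Bounded arrays}

The Pascal array $\cos(\pi(i-j)/3)$ is bounded and is annihilated by $D$. Every bounded Pascal array behaves approximately in this way.

\begin{lemma}\label{lem:liouville}
For each $m\ge1$ there is a constant $C_m$ such that, if $R\ge2m$ and $u$ is a Pascal array on $B(z,R)$ with $|u|\le1$, then $|D^mu(z)|\le C_mR^{1-m/2}$.
\end{lemma}

\begin{proof}
Let $\Delta=1-Z_1-Z_2$, $\Delta^*=1-Z_1^{-1}-Z_2^{-1}$, and
\[
P=(-Z_1Z_2\Delta^*)^m(1-\Delta\Delta^*/9)^{R-m}.
\]
Since $-Z_1Z_2\Delta^*=D-\Delta$, the Laurent polynomial $P-D^m$ is a multiple of $\Delta$. Its exponents lie in $[-R,R]^2$. Newton polygons add under multiplication, so it is a linear combination of translates of $\Delta$ with exponents in this square. Hence $D^mu(z)=Pu(z)$.

On the torus $|Z_1|=|Z_2|=1$, with $s=|\Delta|\in[0,3]$, we have
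\[
|P|=s^m(1-s^2/9)^{R-m}\le s^me^{-s^2R/18}\le C_m'R^{-m/2}.
\]
By Parseval and Cauchy--Schwarz, the absolute values of the coefficients of $P$ sum to at most $(2R+1)C_m'R^{-m/2}$.
\end{proof}

\subsection{Integral multiples}

Fix a vertex $z=(I,J)$. Let $g=t^I(1-t)^J$ and $\Phi=1-t(1-t)$, and for a polynomial $F$ define
\[
\beta(F)=\operatorname*{Res}_{t=0}\frac{F}{t(1-t)g},\qquad
\partial F=t(1-t)F'+\bigl(Jt-I(1-t)\bigr)F.
\]
Then $\beta(t^k(1-t)^l)=b(I-k,J-l)$ for $k\ge0$ and $0\le l\le J$. So multiplication by $t$, $1-t$, $\Phi$ corresponds to applying $Z_1$, $Z_2$, $D$. Both $1-\Phi$ and $\Phi-\frac12=\frac12(t^2+(1-t)^2)$ have nonnegative coefficients as polynomials in $t$ and $1-t$. It follows that
\begin{equation}\label{eq:size}
2^{-m}b(z)\le\beta(\Phi^m)\le b(z)\qquad(J\ge2m).
\end{equation}
In particular $b(z)/8\le a(z)\le b(z)$ when $J\ge6$.

From $\partial F=t(1-t)g\,(F/g)'$ we get
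\begin{equation}\label{eq:partial}
\beta(\partial F)=0,\qquad \partial(gG)=t(1-t)gG'.
\end{equation}
The operator $\partial$ raises degrees by at most one, and it sends multiples of $\Phi^{m+1}$ to multiples of $\Phi^m$. Since $t(1-t)=1-\Phi$, both $t$ and $1-t$ are units in $\Z[t]/(\Phi^m)$. We write $\Z[t]_n$ for the integer polynomials of degree at most $n$.

\begin{lemma}\label{lem:divide}
Let $m\ge1$ and $n\ge2m+2$. If $r\beta$ is integral on the multiples of $\Phi^m$ in $\Z[t]_n$, then $(2m)!\,r\beta$ is integral on $\Z[t]_n$. In particular, if $3\le h\le J$ and $ra$ is integral on $\nabla(z,h)$, then so is $720rb$.
\end{lemma}

\begin{proof}
Given $F\in\Z[t]_n$, choose $H\in\Z[t]_{2m-1}$ with $t(1-t)gH\equiv F\pmod{\Phi^m}$, and then $G\in\Z[t]$ with $G'=(2m)!\,H$. Let $E$ be the remainder of $gG$ modulo $\Phi^{m+1}$. By \eqref{eq:partial}, the polynomial $(2m)!\,F-\partial E$ is a multiple of $\Phi^m$ in $\Z[t]_n$, and $\beta$ takes the value $(2m)!\,\beta(F)$ on it. For the last assertion take $m=3$ and $n=h+6$, and use $\beta(\Phi^3t^k)=a(I-k,J)$.
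\end{proof}

\begin{lemma}\label{lem:separate}
Let $i,j,s\ge1$. If $r\ne0$ and $rb$ is integral on $(i,j)+[0,s-1]^2$, then
\[
|r|\,b(i,j)\ge\Bigl(\frac{ij}{s(i+j+s)}\Bigr)^{(s-1)/2}.
\]
\end{lemma}

\begin{proof}
Consider the matrix $(b(i+k,j+l))_{0\le k,l<s}$. Remove the factor $(i+j+k)!/(i+k)!$ from row $k$ and the factor $1/(j+l)!$ from column $l$. What remains in column $l$ is a monic polynomial of degree $l$ in $k$. Vandermonde's formula gives the classical value of the determinant,
\[
\prod_{k=0}^{s-1}\frac{k!\,(i+j+k)!}{(i+k)!\,(j+k)!}
\le b(i,j)^s\Bigl(\frac{s(i+j+s)}{ij}\Bigr)^{s(s-1)/2}.
\]
The product of this determinant and $|r|^s$ is a positive integer.
\end{proof}

\subsection{Nearly integral multiples}

For the rest of the paper, $N$ is a large integer and
\begin{gather*}
\eta=\min(p,q)/3,\qquad L=\lfloor N^{1/20}\rfloor,\qquad \epsilon_0=1/(2\cdot98!),\\
\Omega_N=\{(i,j):i,j\ge\eta N,\ i+j\le7N\}.
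\end{gather*}

\begin{proposition}\label{prop:local}
Suppose that $z\in\Omega_N$ and $\|\theta a\|<\epsilon_0$ on $B(z,2L)$. Then there is a rational number $r$ such that $ra$ is integral on $\nabla(z,L)$ and $|\theta-r|\,b(z)<\epsilon_0$.
\end{proposition}

\begin{proof}
Write $z=(I,J)$ and $n=L+6$. On $B(z,2L)$, let $u$ be $\theta a$ minus its nearest integer. Then $u$ is a Pascal array, because $u(y)-u(y-e_1)-u(y-e_2)$ is an integer of absolute value less than $1$.

The polynomials $1,t,\dots,t^5$ and $\Phi^3t^k$, $0\le k\le L$, form a basis of $\Z[t]_n$. Let $\Lambda:\Z[t]_n\to\Z$ be the linear map sending each basis element $F$ to an integer nearest to $\theta\beta(F)$, and put $U=\theta\beta-\Lambda$. Induction on $l$ gives $U(\Phi^3t^k(1-t)^l)=u(I-k,J-l)$ for $k+l\le L$. By Lemma \ref{lem:liouville},
\begin{equation}\label{eq:small}
U(\Phi^{49}t^k)=D^{46}u(I-k,J)=O(L^{-22})=o(1/N)\qquad(0\le k\le n-98).
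\end{equation}

Consider the integer-valued linear map $W=\Lambda\circ\partial=-U\circ\partial$ on $\Z[t]_{n-1}$. For $k\le n-101$, the polynomial $\partial(\Phi^{50}t^k)$ is $\Phi^{49}t^k$ times a polynomial of degree at most three with coefficients $O(N)$. So the integer $W(\Phi^{50}t^k)$ is $o(1)$, hence zero. We may therefore extend $W$ to a linear map $\Z[t]\to\Z$ vanishing on all multiples of $\Phi^{50}$. Note also that $W(t^k)=O(N)$ for $k<100$, since $|U|\le1/2$ on the basis. We claim that
\begin{equation}\label{eq:claim}
W(gG)=0\quad\text{whenever } G\in\Z[t]_{99}\text{ and }\Phi^{49}\mid G'.
\end{equation}

These $G$ form a fixed lattice, so we may take $G$ from a fixed finite basis. Multiplication by $t$ and by $1-t$ on $\Z[t]/(\Phi^{50})$ is given by fixed matrices whose eigenvalues are roots of unity. Their powers grow polynomially, so $|W(gG)|\le N^{O(1)}$.

Now let $\ell$ be a prime with $50<\ell\le L/3$. In $\F_\ell[t]/(\Phi^{50})$ we have $\Phi(t^\ell)=\Phi^\ell=0$. Hence $\F_\ell+\F_\ell t^\ell$ is a subring, and it contains $t^\ell$ and $(1-t)^\ell$. It also contains $G$. Indeed, modulo $\Phi$ we have $t^6=1$, so $t^\ell$ is $t$ or $t^{-1}=1-t$. Thus subtracting a combination of $1$ and $t^\ell$ from $G$ produces a multiple $G_1$ of $\Phi$ in $\F_\ell[t]$, and $G_1'=G'$ is divisible by $\Phi^{49}$. The roots of $\Phi$ are simple, and differentiation lowers by exactly one any order of vanishing between $1$ and $\ell-1$. So $\Phi^{50}\mid G_1$.

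It follows that $gG$ is congruent modulo $(\ell,\Phi^{50})$ to a polynomial
\[
E=t^k(1-t)^l(\alpha+\alpha't^\ell)\in\Z[t]_{n-1},
\]
where $k,l\in[0,\ell)$ are the residues of $I,J$ modulo $\ell$. The identity
\[
\partial\bigl(t^k(1-t)^l\bigr)=t^k(1-t)^l\bigl((k-I)(1-t)+(J-l)t\bigr),
\]
used also with $k+\ell$ in place of $k$, shows that $\ell\mid\partial E$. Therefore $W(gG)\equiv\Lambda(\partial E)\equiv0\pmod\ell$. By Chebyshev's estimate the product of these primes is at least $e^{cL}$, which exceeds $N^{O(1)}$. This proves \eqref{eq:claim}.

Let $\mathcal I$ be the group of multiples of $\Phi^{49}$ in $\Z[t]_n$, and suppose that $F\in\mathcal I$ and $\beta(F)=0$. For $k<n$, the polynomial $\partial t^k$ has leading term $(I+J-k)t^{k+1}\ne0$. Counting dimensions, these $n$ polynomials span over $\mathbb Q$ the kernel of $\beta$ in degree at most $n$. So a nonzero integer multiple of $F$ equals $\partial E$ for some $E\in\Z[t]_{n-1}$. Write $E\equiv gG\pmod{\Phi^{50}}$ with $G\in\Z[t]_{99}$. Then \eqref{eq:partial} gives $\Phi^{49}\mid G'$, and \eqref{eq:claim} gives $\Lambda(\partial E)=W(gG)=0$. Thus $\Lambda(F)=0$.

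We conclude that $\Lambda=r\beta$ on $\mathcal I$, where $r=\Lambda(\Phi^{49})/\beta(\Phi^{49})$. By \eqref{eq:size} and \eqref{eq:small},
\[
|\theta-r|\,b(z)\le2^{49}|U(\Phi^{49})|<\epsilon_0.
\]
On $\nabla(z,L)$ we therefore have $\|ra\|<2\epsilon_0=1/98!$. But $98!\,ra$ is integral there by Lemma \ref{lem:divide}, so $ra$ is integral.
\end{proof}

\section{Binomial coefficients along a random path}

Put $K=56/\eta$ and $\epsilon=\epsilon_0K^{-51}$. Along an edge in $\Omega_N$, the array $b$ increases by a factor at most $7/\eta$. By \eqref{eq:size}, both $a$ and $b$ grow by a factor at most $K$. Given $\theta$, call a vertex $v$ \emph{marked} if $\|\theta a(v)\|\ge\epsilon$. We shall show that the walk meets many marked vertices, provided that
\begin{equation}\label{eq:theta}
\|\theta\|\ge2^{-\eta N}.
\end{equation}

\subsection{Voids and their walls}

\begin{lemma}\label{lem:void}
Suppose that $r\notin\Z$, that $v\in\Omega_N$, and that $ra$ is integral on $\nabla(v,L)$. Let $n_0=|v|-L$. Then there is a vertex $(I,J)\ge v$, with $I,J<n_0$, such that $ra$ and $720rb$ are integral on
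\[
V=\{y\le(I,J):|y|\ge n_0\},
\]
and such that, modulo $1$,
\begin{align*}
ra(I+1,j)&\equiv\kappa &&(n_0-I-1\le j\le J),\\
ra(i,J+1)&\equiv\kappa' &&(n_0-J-1\le i\le I),
\end{align*}
where $\|\kappa\|,\|\kappa'\|\ge1/(720n_0)$.
\end{lemma}

\begin{proof}
Extend the part of $\nabla(v,L)$ in level $n_0$ to a maximal interval of that level on which $ra$ is integral. It does not reach the axes, where $a=1$. Call its endpoints $(I,n_0-I)$ and $(n_0-J,J)$. By Pascal's recurrence, $ra$ is integral on $V$ and is constant modulo $1$ on each of the two displayed segments. By maximality the constants are not integers. Lemma \ref{lem:divide} shows that $720rb$ is integral on $V$.

Finally, $a(I+1,J)-b(I+1,J)$ is an integer combination of values of $b$ on $V$, and $(I+1)b(I+1,J)=(I+J+1)b(I,J)$. Hence $720(I+1)\kappa\in\Z$, and likewise $720(J+1)\kappa'\in\Z$.
\end{proof}

Borrowing a word from \cite{AP}, we call $V$ a \emph{void} for $r$, with \emph{initial level} $n_0$ and \emph{tip} $(I,J)$. The two segments are its \emph{walls}.

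\begin{lemma}\label{lem:round}
There is $c_0>0$ with the following property. Assume \eqref{eq:theta}. Let $z$ have both coordinates at least $2\eta N$, let $|z|\le3N$, and let $H\ge3L^2$ be an integer. If
\[
\PP_z(S_n\text{ is marked for some }1\le n\le2H)<c_0,
\]
then $z[H]$ lies in a void of initial level at most $|z|+2L^2$, for a rational number $r$ with $|\theta-r|\,b(z[H])\le1$.
\end{lemma}

\begin{proof}
We first find a void. Consider the squares $B(z[L^2+10Lk],2L)$ for $0\le k<L/10$. Suppose that each contains a marked vertex $v_k$, and let $Y$ count the $v_k$ visited by the walk. Each is visited with probability comparable to $1/L$. The levels of $v_k$ and $v_{k'}$ differ by at least $L|k-k'|$. So \eqref{eq:llt} gives
\[
\EE_zY\ge c,\qquad \EE_zY^2\le C+\sum_{k<k'}\frac{C}{L\sqrt{L(k'-k)}}\le C.
\]
Hence $\PP_z(Y>0)\ge(\EE_zY)^2/\EE_zY^2\ge c$, which contradicts the hypothesis if $c_0$ is small.

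So one of the squares, say $B(v,2L)$, has no marked vertex. Let $r$ be given by Proposition \ref{prop:local}. Since $|\theta-r|<1/b(v)\le2^{-\eta N}$, we have $r\notin\Z$. Lemma \ref{lem:void} supplies a void $V$ with tip $(I,J)$ and initial level $n_0=|v|-L\le|z|+2L^2$. As $I+J<2n_0$, the portions of the walk considered below lie in $\Omega_N$. Put
\[
V_0=\{y\in V:|\theta-r|\,|a(y)|<\epsilon\}.
\]
This set contains $\nabla(v,L)$, where $|\theta-r|a=\|\theta a\|<\epsilon$. We claim that, with probability at least some $c_1>0$, the walk enters $V_0$ at level $n_0$ and is at a marked vertex at most $50$ steps after it first leaves $V_0$.

With probability at least $c$, the walk visits a point $y=v-(l,L-l)$ with $L/3\le l\le2L/3$. Restart it there. It reaches one of the lines $i=I$, $j=J$ before leaving $V$. The two cases are symmetric, so we may assume that $\PP_y(\xi\le J)\ge1/2$, where $(I,\xi)$ is its first vertex on the line $i=I$. Note that $\xi\ge y_2\ge n_0-I+L/3$.

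Choose $h\in\{1,2,4,\dots\}$ with $2^{-51}<h^{50}\|\kappa\|\le1/2$. Then $h=O(N^{1/50})=o(\sqrt L)$. Pascal's recurrence gives
\[
(1-Z_2^h)^{50}a=(1+Z_2+\dots+Z_2^{h-1})^{50}Z_1^{50}a.
\]
For $y_2\le j\le J$, the right side at $(I+51,j)$ is a sum of $h^{50}$ values of $a$ on the wall. Hence $(1-Z_2^h)^{50}ra(I+51,j)\equiv h^{50}\kappa\pmod 1$. So one of $j,j-h,\dots,j-50h$ belongs to
\[
\mathcal J=\{j'\le J:\|ra(I+51,j')\|>2^{-101}\}.
\]
The law of $\xi-y_2$ is negative binomial with parameter $I-y_1\ge L/3$. It is unimodal and its atoms are $O(L^{-1/2})$, so a translation by at most $50h$ changes it by $o(1)$ in total variation. Thus
\[
\frac12\le\sum_{k=0}^{50}\PP_y(\xi-kh\in\mathcal J)\le51\,\PP_y(\xi\in\mathcal J)+o(1).
\]

With probability at least $c$, therefore, $\xi\in\mathcal J$ and the walk goes straight from $(I,\xi)$ to $(I+51,\xi)$. Suppose that this happens. If the walk first leaves $V_0$ at a vertex of $V$, then $\|\theta a\|=|\theta-r|a\in[\epsilon,K\epsilon]$ at that vertex, so it is marked. Otherwise it first leaves $V_0$ at $(I+1,\xi)$, and $50$ steps later
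\[
\|\theta a(I+51,\xi)\|>2^{-101}-K^{51}\epsilon>\epsilon.
\]
This proves the claim.

Take $c_0<c_1/2$. The claim and the hypothesis give $\PP_z(S_{2H-50}\in V_0)\ge c_1/2$. By the law of large numbers, $S_{2H-50}\ge z[H]$ with probability $1-o(1)$. So some vertex of $V_0$ is $\ge z[H]$. Since $|z[H]|\ge n_0$, we get $z[H]\in V$, and \eqref{eq:size} gives $|\theta-r|\,b(z[H])\le8\epsilon$.
\end{proof}

\subsection{Counting marked vertices}

The walk may spend a long time in one void. The next proof shows that it cannot then pass directly to a long stay in another.

\begin{proposition}\label{prop:many}
There is $\delta>0$ with the following property. Assume \eqref{eq:theta}, and let $z$ be a vertex of level $N$ with both coordinates at least $2\eta N$. With $\PP_z$-probability at least $1-N^{-\delta}$, at least $\delta\log N$ of the vertices $S_1,\dots,S_{2N}$ are marked.
\end{proposition}

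\begin{proof}
Call a vertex \emph{$H$-exposed} if the walk from it meets a marked vertex in its next $2H$ steps with probability at least $c_0$. A \emph{trial} is a stretch of $2H$ steps begun, at a stopping time, from an $H$-exposed vertex. It succeeds if it meets a marked vertex. Given a sequence of nonoverlapping trials, Azuma's inequality bounds by $e^{-ck}$ the probability that at least $k$ are made and fewer than $c_0k/2$ of the first $k$ succeed. So it suffices to make $c\log N$ such trials before time $2N$, outside an event of probability $O(N^{-1/20})$.

Let $H=\lfloor\sqrt N\rfloor$, and inspect the walk at the times $2kH$, $0\le k<\log N$. If all these vertices are $H$-exposed, we have enough trials. Otherwise let $v$ be the first that is not. Lemma \ref{lem:round} gives a rational $r$ with $|\theta-r|\,b(v[H])\le1$, and a void $V$ for $r$ with tip $(I,J)\ge v[H]$ and initial level $n_0\le|v|+2L^2=N+o(N)$.

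Let $y$ be the first vertex of the walk after $v$ for which
\begin{equation}\label{eq:exit}
y\not\le(I,J)\qquad\text{or}\qquad|\theta-r|\,b(y)>1.
\end{equation}
Then $y\le(I+1,J+1)$ and $y\not\le v[H]$, so $n_0\le|y|\le2n_0$. Also $|\theta-r|\,b(y)\le K$.

If both coordinates of $y$ are within $N^{1/5}$ of those of the tip, then the walk crosses level $I+J$ at one of $O(N^{1/5})$ specified vertices. That level is at least $H-1$ steps from $v$, so by \eqref{eq:llt} this has probability $O(N^{-1/20})$. We discard this event. By symmetry we may then assume that $J-y_2>N^{1/5}$.

Put $\Gamma=\lceil2/\eta\rceil$. We claim that for $3L^2\le s\le N^{1/6}$, every vertex reachable from $y$ in $s$ steps is $\Gamma s$-exposed. If not, Lemma \ref{lem:round} gives a rational $r'$ with $|\theta-r'|\,b(y)\le1$, and a void $V'$ for $r'$ containing every vertex $\le y+(4s,4s)$ of level at least $|y|+2s$. Both voids contain the square
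\[
y+(-s,3s)+[0,s-1]^2.
\]
So $720(r-r')b$ is integral on this square, and at the corner $y+(-s,3s)$ its absolute value is at most $720(K+1)K^{3s}$. If $r\ne r'$, Lemma \ref{lem:separate} bounds the same quantity below by $(cN^{5/6})^{(s-1)/2}$, which is impossible for large $N$. Thus $r=r'$. The second alternative in \eqref{eq:exit} now fails, so $y_1=I+1$. But then $y+(0,2s)$ lies both in $V'$, where $ra$ is integral, and on a wall of $V$, where it is not. This proves the claim.

Let $s_k=3L^2(1+2\Gamma)^k$. As long as $s_k\le N^{1/6}$, the stretch between $s_k$ and $s_{k+1}$ steps after $y$ is a trial. Since $L^2\le N^{1/10}$, there are at least $c\log N$ of these, and they end by time $N+o(N)$.
\end{proof}

\begin{thm}\label{thm:third}
Let $0<p<1$ and $\theta\in\mathbb R\setminus\Z$. For $\mu_p$-almost every $x$, there are infinitely many $n$ with $\|\theta d_n(x)\|\ge1/3$.
\end{thm}

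\begin{proof}
Choose $R\ge6$ with $C_3R^{-1/2}<\epsilon$. Condition \eqref{eq:theta} holds for all sufficiently large $N$. With probability tending to $1$, the walk $S_n+(R,R)$ crosses level $N$ with both coordinates at least $2\eta N$. By Proposition \ref{prop:many}, it almost surely meets infinitely many marked vertices.

If $\|\theta b\|<1/3$ throughout a square $B(v,R)\subset\N^2$, then $\theta b$ minus its nearest integer is a Pascal array there, and Lemma \ref{lem:liouville} shows that $v$ is not marked. So for infinitely many $n$, the square $S_n+[0,2R]^2$ contains a vertex with $\|\theta b\|\ge1/3$. At each such time, the conditional probability of visiting that vertex is at least $\min(p,q)^{4R}$. L\'evy's zero--one law completes the proof.
\end{proof}

\begin{remark}
The example $\theta=1/3$ shows that the constant cannot be increased.
\end{remark}

\section{Weak mixing}

In this section we fix an arbitrary ordering. We show that each marked vertex causes some cancellation in the twisted ergodic sums of $T$.

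\subsection{A kink lemma for all orderings}

For the standard ordering, the two paths from $z$ to $z+(1,1)$ differ in weight by $b(z)$; this is the Kink Lemma of \cite{MP}. Other orderings give other differences. For example, if the ordering alternates from level to level, the differences are values of $Db$. The array $a$, however, can always be recovered.

\begin{lemma}\label{lem:kink}
There is an absolute constant $R$ such that, for every $\theta$ and every vertex $z$, two paths $\gamma,\gamma'$ from $z$ to $z^*=z+(2R,2R)$ satisfy
\[
\|\theta(w(\gamma)-w(\gamma'))\|\ge\frac{\|\theta a(z+(R,R))\|}{32(2R+1)^2}.
\]
\end{lemma}

\begin{proof}
Take $R\ge6$ with $C_3R^{-1/2}<1$. Let $\omega$ be the maximum of the left side over all pairs of paths, and let $y=z+(R,R)$. For each $v\in B(y,R)$ introduce two symbols $v^-,v^+$. Let $\phi(v^-)$ be the weight of some path from $v$ to $z^*$, and let $\phi(v^+)=\phi(v^-)+b(v)$.

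Suppose that the first and second edges into $v$ come from vertices $v_1$ and $v_2$ of the square. Two paths from a common vertex of the square to $z^*$ can be given a common beginning at $z$. Hence
\[
\|\theta(\phi(v_1^-)-\phi(v^-))\|\le\omega,\qquad
\|\theta(\phi(v_2^-)-b(v_1)-\phi(v^-))\|\le\omega.
\]
For each such triple, join $v^-$ to $v_1^-$, join $v_1^+$ to $v_2^-$, and join $v_2^+$ to $v^+$. This defines a graph on $2(2R+1)^2$ symbols, along each edge of which $\theta\phi$ changes by at most $2\omega$ modulo $1$.

If $\chi$ is the indicator function of a connected component, then $u(v)=\chi(v^+)-\chi(v^-)$ is a Pascal array on $B(y,R)$ with values in $\{0,\pm1\}$. By Lemma \ref{lem:liouville}, the integer $D^3u(y)$ is zero. Now substitute $b(v)=\phi(v^+)-\phi(v^-)$ in $a(y)=D^3b(y)$. This expresses $a(y)$ as a sum of eight values of $\phi$ minus eight others, counted with multiplicity. The equations $D^3u(y)=0$ say that each component contributes equally many terms of each sign. Pairing the terms within components gives $\|\theta a(y)\|\le8\cdot2(2R+1)^2\cdot2\omega$.
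\end{proof}

For vertices $v,v'$, put
\[
Q(v,v')=\sum_{\gamma}\PP_v(\gamma)\,e(\theta w(\gamma)),
\]
the sum being over the paths from $v$ to $v'$.

\begin{lemma}\label{lem:contract}
There is $\delta_1>0$ such that, for $\theta$ and $z$ as in Proposition \ref{prop:many},
\[
\sum_{|z'|=4N}|Q(z,z')|\le N^{-\delta_1}.
\]
\end{lemma}

\begin{proof}
Let $G(v)=\sum_{|z'|=4N}|Q(v,z')|\le1$. If $|v|+k\le4N$, then $G(v)\le\sum|Q(v,v')|G(v')$, where $v'$ runs over level $|v|+k$. Since $|Q(v,v')|\le\PP_v(S_k=v')$, Cauchy--Schwarz gives
\[
G(v)^2\le\Bigl(\sum_{|v'|=|v|+k}|Q(v,v')|\Bigr)\EE_v\bigl[G(S_k)^2\bigr].
\]
The first factor is at most $1$. If $v+(R,R)$ is marked and $k=4R$, it is at most $1-c$, because Lemma \ref{lem:kink} gives two paths with the same endpoint, each of probability $(pq)^{2R}$, whose phases are a definite distance apart.

Iterate this inequality from $z$, using $k=4R$ whenever $v+(R,R)$ is marked and there is room, and $k=1$ otherwise. We obtain $G(z)^2\le\EE_z[(1-c)^{Y/(4R)}]$, where $Y$ counts the $n\le2(N+2R)$ for which $S_n+(R,R)$ is marked. Now apply Proposition \ref{prop:many} with $N+2R$ and $z+(R,R)$ in place of $N$ and $z$.
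\end{proof}

\subsection{The rate of weak mixing}

Let $f:X\to\mathbb C$ have mean zero and depend only on the first $n_f$ coordinates. Constants may now depend on $f$. For $n\ge n_f$, define
\[
F_n(z)=\EE\bigl[f\,e(\theta\rho_n)\mid S_n=z\bigr],\qquad \psi_n(\theta)=\EE|F_n(S_n)|^2.
\]
Thus $F_n(z)$ is the twisted average of $f$ up the tower at $z$.

\begin{lemma}\label{lem:twisted}
We have $\psi_n(\theta)\le C/n$ for all $\theta$. Moreover there is $\alpha\in(0,1)$ such that $\psi_n(\theta)\le C/n^2$ whenever $\|\theta\|\ge2^{-\alpha n}$.
\end{lemma}

\begin{proof}
Let $\pi(z)=\mu_p(S_{|z|}=z)$. For $|z'|=n'\ge n$ we have
\[
\pi(z')F_{n'}(z')=\sum_{|z|=n}\pi(z)F_n(z)Q(z,z'),\qquad
\sum_{|z|=n}\pi(z)|Q(z,z')|\le\pi(z').
\]
By Cauchy--Schwarz,
\[
\psi_{n'}(\theta)\le\sum_{|z|=n}\pi(z)|F_n(z)|^2\sum_{|z'|=n'}|Q(z,z')|.
\]
In particular $\psi_n(\theta)$ is nonincreasing in $n$. The probability that $S_N$ has a coordinate less than $2\eta N$ is $O(e^{-cN})$. So under \eqref{eq:theta}, Lemma \ref{lem:contract} gives
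\[
\psi_{4N}(\theta)\le N^{-\delta_1}\psi_N(\theta)+Ce^{-cN}.
\]
Fix an integer $k\ge2/\delta_1$ and apply this $k$ times, starting with $N=\lfloor4^{-k}n\rfloor$. This proves the second assertion, with $\alpha=4^{-k}\eta/2$.

By exchangeability, $\EE[f\mid S_n]$ is also the conditional expectation of the average of $\lfloor n/n_f\rfloor$ independent copies of $f$, evaluated on disjoint blocks of coordinates. Hence $\psi_n(0)\le C/n$. If $\|\theta\|<2^{-\alpha n}$, put $m=\lfloor\alpha n/2\rfloor$. Then $|e(\theta\rho_m)-1|\le C2^{-\alpha n/2}$, so for large $n$
\[
\psi_n(\theta)\le\psi_m(\theta)\le2\psi_m(0)+C2^{-\alpha n}\le C/n.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:wm}
For every ordering of the Pascal graph and every $p\in(0,1)$, the system $(X,T,\mu_p)$ is weakly mixing. For cylinder sets $A,A'$ and all $M\ge2$,
\begin{equation}\label{eq:main}
\frac1M\sum_{m=0}^{M-1}\bigl|\mu_p(T^{-m}A\cap A')-\mu_p(A)\mu_p(A')\bigr|\le\frac{C}{\log M},
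\end{equation}
where $C$ depends only on $p,A,A'$. When $A=A'=\{x:x_1=0\}$, the left side is at least $c/\log M$, where $c>0$ depends only on $p$.
\end{thm}

\begin{proof}
It suffices to consider large $M$. With $f$ as above, put
\[
f_M^\theta=\frac1M\sum_{m=0}^{M-1}e(m\theta)\,f\circ T^m,\qquad n=\lfloor\tfrac12\log_2M\rfloor.
\]
An orbit segment consists of complete passages through towers of level $n$ and at most two incomplete ones. A complete passage through the tower at $z$ contributes a term of modulus $b(z)|F_n(z)|$ to the sum. So
\[
|f_M^\theta|\le\frac1M\sum_{m=0}^{M-1}|F_n(S_n\circ T^m)|+\frac{2^{n+1}\sup|f|}{M}.
\]
By Lemma \ref{lem:twisted},
\begin{equation}\label{eq:twisted}
\|f_M^\theta\|_2^2\le\frac{C}{\log M}\ \text{ for all }\theta,\qquad
\|f_M^\theta\|_2^2\le\frac{C}{(\log M)^2}\ \text{ if }\|\theta\|\ge M^{-\alpha/3}.
\end{equation}

Let $\sigma$ be the spectral measure of $f$, so that $\langle f\circ T^m,f\rangle=\int e(m\theta)\,d\sigma(\theta)$. For every $k\ge1$,
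\[
\|f_k^0\|_2^2=\int\Bigl|\frac1k\sum_{m=0}^{k-1}e(m\theta)\Bigr|^2d\sigma(\theta)
\ge c\,\sigma\{\|\theta\|\le1/(2k)\}.
\]
Hence $\sigma\{\|\theta\|<M^{-\alpha/3}\}\le C/\log M$. Use the first bound of \eqref{eq:twisted} on this set and the second bound elsewhere. This gives
\[
\frac1M\sum_{|m|<M}\Bigl(1-\frac{|m|}M\Bigr)|\langle f\circ T^m,f\rangle|^2
=\int\|f_M^{-\theta}\|_2^2\,d\sigma(\theta)\le\frac C{(\log M)^2}.
\]
Replacing $M$ by $2M$ and applying Cauchy--Schwarz, we get
\[
\frac1M\sum_{m=0}^{M-1}|\langle f\circ T^m,f\rangle|\le\frac C{\log M}.
\]
Polarization yields \eqref{eq:main}. Weak mixing follows, since finite unions of cylinders are dense in the measure algebra.

For the lower bound, let $f=\mathbf 1_{\{x_1=0\}}-p$ and $h=\EE[f\mid S_n]$. Then $h=i/n-p$ when $S_n=(i,j)$, so $\langle f,h\rangle=\|h\|_2^2=pq/n$. This time take $n=\lceil C\log M\rceil$, with $C$ so large that \eqref{eq:tops} is at most $M^{-2}$. For $0\le m<M$ we then have $h\circ T^m=h$ outside a set of measure at most $1/M$. Hence $\langle f_M^0,h\rangle=pq/n+O(1/M)$, and
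\[
\frac2M\sum_{m=0}^{M-1}|\langle f\circ T^m,f\rangle|\ge\|f_M^0\|_2^2
\ge\frac{\langle f_M^0,h\rangle^2}{\|h\|_2^2}\ge\frac c{\log M}.\qedhere
\]
\end{proof}

\begin{remark}
Code orbits by their first $k$ edges. The image of $\mu_p$ has full support in the subshift generated by the words read up the towers, and by Theorem \ref{thm:wm} its Cartesian square is ergodic. This recovers the topological weak mixing proved in \cite{MP,FPS}.
\end{remark}

\section{Questions}

We have not been able to decide whether $(X,T,\mu_p)$ is mixing. Our estimates control correlations only on average, and they do not exclude a sparse sequence of rigidity times. The questions of \cite{MP} about rank, joinings and spectral multiplicity are also not settled here.

Adams and Petersen \cite{AP} conjectured that $\lambda^{d_n(x)}\to1$ along even one path forces $\lambda=1$. Theorem \ref{thm:third} leaves an exceptional null set of paths for each $\lambda$. The obstacle is that Proposition \ref{prop:local} needs a large square without marked vertices, which convergence along a single path does not obviously supply.

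It would also be interesting to extend Theorem \ref{thm:wm} to the generalized Pascal adics, whose tower heights are the coefficients of the powers of a fixed polynomial.

\end{document}
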